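\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,fullpage}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\i}{{\rm i}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}
\let\phi\varphi
\let\le\leqslant
\let\ge\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
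\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*),nosep}

\begin{document}

\title{Fibre Homogenisation and Absolutely Continuous Spectrum in Quasi-Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider second-order elliptic systems on $\R^d$, and the Maxwell system, with analytic quasi-periodic coefficients of arbitrary contrast. We prove that, for almost every frequency matrix and every phase, the spectrum near the origin is purely absolutely continuous. This part of the spectrum is carried by quasi-periodic Bloch waves with non-zero group velocity, and the corresponding transport is ballistic. There is no restriction on the dimension or on the number of frequencies. The proof repeats, on an infinite sequence of scales, the splitting of a fibre into a uniformly invertible part and a singular part that underlies fibre homogenisation.
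\end{abstract}

\section{Introduction}

The subject of this article is the propagation of long waves through a quasi-periodic medium. The model problem is
\[
\partial_t^2u+\cH u=0,\qquad \cH=-\dive a(\phi+\Lambda^Tx)\grad\quad\text{in }L^2(\R^d),
\]
where $a$ is a positive definite matrix function on the torus $\T^m=\R^m/2\pi\Z^m$, $\Lambda\in\R^{d\times m}$ is the matrix of frequencies and $\phi\in\T^m$ is a phase. At low energy one expects such a medium to behave like a homogeneous one. For this to be true for all time, the spectrum of $\cH$ should be absolutely continuous near the origin, and waves should leave every bounded region at a positive speed.

Homogenisation gives partial information on this question. The stationary theory goes back to Kozlov \cite{Ko}; see \cite{NWXZ} for recent quantitative results. For the wave equation, Benoit and Gloria \cite{BeGl} constructed approximate Bloch waves and obtained ballistic transport on long but finite time intervals. Duerinckx and Gloria \cite{DuGl} deduced from homogenisation that the lower spectrum of a \emph{periodic} acoustic operator is purely absolutely continuous. In the quasi-periodic case they obtained lower bounds on the localisation length of possible eigenstates. Whether such eigenstates exist, and what the spectral type is, remained open.

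More is known for Schr\"odinger operators. For $d=1$, Eliasson \cite{El} proved pure absolute continuity at weak coupling and at high energy, by methods for ordinary differential equations. For $d\ge2$, an absolutely continuous \emph{component} at high energy was constructed in \cite{KaSh,KPS}, and eigenvalues were excluded in a weak-coupling regime in \cite{Shi}. These multi-dimensional results do not rule out singular continuous spectrum, and they treat the potential as a perturbation of the Laplacian. For $\cH$ the oscillations are in the principal part and are not small. To our knowledge, for $d\ge2$ and general $a$, neither the absence of small eigenvalues nor the presence of any absolutely continuous spectrum was known.

Here we answer the question for analytic $a$ and almost every $\Lambda$: \emph{there is $E_0>0$ such that, for every $\phi$, the spectrum of $\cH$ in $[0,E_0)$ is purely absolutely continuous, and the transport there is ballistic.} The same holds for elasticity and for the Maxwell system; see Theorems \ref{t:sys} and \ref{t:max}.

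Our starting point is the fibre homogenisation of Cooper and Waurick \cite{CW}. They split each Floquet--Bloch fibre of a periodic problem into a space $R(\theta)$, where the underlying constant-coefficient operator is uniformly invertible, and a remainder $N(\theta)$. The problem then reduces, whatever the contrast, to a matrix on $N(\theta)$, and this matrix is kept as a function of $\theta$ instead of being replaced by a limit. In a quasi-periodic medium the momenta $\theta+\Lambda n$, $n\in\Z^m$, of a fibre are typically dense, and one splitting is not enough. It does, however, confine the difficulty to a very small set of momenta, and this supplies the small parameter that the coefficients lack. We then split again on each of a sequence of scales. At every step the reduced matrix on the singular part is holomorphic in $\theta$, which forces the next singular set to be much smaller still.

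The iteration follows the scheme devised by Bourgain \cite{Bo} for lattice operators with a large potential and extended by Jitomirskaya, Liu and Shi \cite{JLS}. In particular, the use of Cartan's estimate for a Schur complement is taken from \cite{BGS,Bo}, and the semi-algebraic elimination of frequencies from \cite{BG,Bo}. We prove the versions that we need. The idea that localisation in the fibres should produce extended states is Aubry duality, see \cite{GJLS}. Localisation in the fibres does not by itself exclude singular continuous spectrum. For this we show that group velocities vanish only on a null set of fibres (Proposition \ref{p:vel}).

Our method has limits: the null set of excluded frequencies is not described by an arithmetic condition, and we do not decide whether the spectrum has gaps near the origin. The abstract result is stated in Section \ref{s:abs} and proved in Sections \ref{s:abs}--\ref{s:bloch}. Sections \ref{s:sys} and \ref{s:max} contain the applications.

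\section{Abstract fibre homogenisation in quasi-periodic media}\label{s:abs}

Fix $d,m,q\in\N$ and a cube $W\subseteq\R^{d\times m}$. On real vectors and frequency matrices $|\cdot|$ is the maximum norm, and a cube of radius $r$ is a closed ball for this norm. On $\C^q$ we use the Euclidean norm. We write $Q_r\coloneqq\{n\in\Z^m;|n|\le r\}$ and $D\coloneqq-\i\nabla$. For $\Lambda\in W$ and $\phi\in\T^m$, consider
\[
\cH_\phi\coloneqq\sum_{\alpha}c_\alpha(\phi+\Lambda^Tx,\Lambda)D^\alpha\colon[H^2(\R^d)]^q\subseteq[L^2(\R^d)]^q\to[L^2(\R^d)]^q,
\]
where $\alpha$ runs over the multi-indices of order at most two. Expand the symbol as
\[
\sum_\alpha c_\alpha(y,\Lambda)\xi^\alpha=\sum_{j\in\Z^m}h_j(\xi,\Lambda)e^{\i j\cdot y}\qquad(y\in\T^m).
\]
The fibre of $\cH_\phi$ at $\theta\in\R^d$ is the infinite matrix $H(\theta)$ given by
\[
(H(\theta)u)(n)\coloneqq\sum_{n'\in\Z^m}h_{n-n'}(\theta+\Lambda n',\Lambda)u(n').
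\]
It acts on \emph{tempered}, that is polynomially bounded, sequences $u\colon\Z^m\to\C^q$. We denote the $\ell^2$ norm by $\|\cdot\|$ and set, for $\beta>0$ and $p\in\Z^m$,
\[
\|u\|_{\beta,p}\coloneqq\sup_ne^{-\beta|n-p|}|u(n)|,\qquad\|u\|_\beta\coloneqq\|u\|_{\beta,0}.
\]
The first splitting of the fibre is
\[
N_\delta(\theta)\coloneqq\{n\in\Z^m;|\theta+\Lambda n|<\delta\},\qquad R_\delta(\theta)\coloneqq\Z^m\setminus N_\delta(\theta).
\]

\begin{hypothesis}\label{hyp}
There are $\gamma\in(0,1]$ and $C_0,L\ge1$ with the following properties.
\begin{enumerate}
\item\label{h1} Each $h_j$ is a matrix polynomial of degree at most two in $(\xi,\Lambda)$, with coefficients bounded by $C_0e^{-2\gamma|j|}$.
\item\label{h2} Each $\cH_\phi$ is symmetric and non-negative, and the principal symbol is positive definite for $y\in\T^m$, $\xi\ne0$.
\item\label{h3} If $\Lambda\in W$, $\delta\in(0,1]$ and $Q_L\subseteq R_\delta(\theta)$, then every tempered $u$ satisfies
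\[
|u(0)|\le C_0\delta^{-2}\|H(\theta)u\|_\gamma+\tfrac14\|u\|_\gamma.
\]
\end{enumerate}
\end{hypothesis}

By elliptic regularity, $\cH_\phi$ is selfadjoint and $(\cH_\phi\pm\i)^{-1}\colon L^2\to H^2$ is norm-continuous in $\phi$. The selfadjoint realisation of $H(\theta)$ is given by Lemma \ref{l:dual} below. We can now state the abstract result.

\begin{theorem}\label{t:main}
Assume Hypothesis \ref{hyp}. For almost every $\Lambda\in W$ there is $E_0>0$ such that the following hold with $I\coloneqq(-E_0,E_0)$.
\begin{enumerate}
\item\label{m1} For every $\phi\in\T^m$, the spectrum of $\cH_\phi$ in $I$ is purely absolutely continuous.
\item\label{m2} For almost every $\theta$, the spectrum of $H(\theta)$ in $I$ is pure point. Every eigenvector $\psi$ with eigenvalue in $I$ decays exponentially and satisfies $\langle\partial_1H(\theta)\psi,\psi\rangle\ne0$.
\item\label{m3} For every $\phi\in\T^m$ and every $f$ in the range of $1_I(\cH_\phi)$,
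\begin{equation}\label{e:ball}
\lim_{\sigma\downarrow0}\limsup_{|t|\to\infty}\int_{|x|\le\sigma|t|}\big|e^{-\i t\sqrt{\cH_\phi}}f\big|^2\,dx=0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item Hypothesis \ref{hyp} \ref{h3} takes the place of the uniform invertibility on $R(\theta)$ in \cite[Section 2]{CW}. It involves no smallness of the coefficients.
\item An eigenvector $\psi$ of $H(\theta)$ gives the Bloch wave $e^{\i\theta\cdot x}\sum_n\psi(n)e^{\i n\cdot(\phi+\Lambda^Tx)}$ of $\cH_\phi$. Formula \eqref{e:exp} below expresses the completeness of these waves.
\end{enumerate}
\end{remark}

Hypothesis \ref{hyp} is in force until the end of Section \ref{s:bloch}. Unless stated otherwise, $C,c>0$ depend only on $d,m,q,W,\gamma,C_0,L$, and `large' means larger than such a constant. We first record the fibre decomposition. Give $\T^m$ its normalised measure and define the unitary map
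\[
\cU\colon L^2(\T^m\times\R^d;\C^q)\to L^2(\R^d;\ell^2),\qquad(\cU g)(\theta)(n)\coloneqq\hat g(n,\theta+\Lambda n),
\]
where $\hat g$ is the unitary Fourier transform in both variables.

\begin{lemma}\label{l:dual}
The matrix $H(\theta)$ is Hermitian for all $\theta$. For almost every $\theta$ it is essentially selfadjoint on the finitely supported sequences, and for bounded Borel functions $F$,
\[
\cU\int_{\T^m}^\oplus F(\cH_\phi)\,d\phi\;\cU^{-1}=\int_{\R^d}^\oplus F(H(\theta))\,d\theta.
\]
\end{lemma}
\begin{proof}
The map $\cU$ turns $D$ into multiplication by $\theta+\Lambda n$, and multiplication by $e^{\i j\cdot(\phi+\Lambda^Tx)}$ into the shift by $j$. Let $\mathcal D_\theta$ be the sequence space with norm $\|(1+|\theta+\Lambda n|^2)u(n)\|$. Then the selfadjoint operator $\widetilde\cH\coloneqq\cU\int^\oplus\cH_\phi\,d\phi\,\cU^{-1}$ has domain $\int^\oplus\mathcal D_\theta\,d\theta$ and acts fibrewise as $H(\theta)$. Hence $H(\theta)$ is Hermitian for almost every $\theta$, and by continuity for all $\theta$.

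Solve $(\widetilde\cH\pm\i)u=e^{-|\theta|}z$, with $z$ running through the standard basis of $\ell^2$. This shows that $(H(\theta)\pm\i)\mathcal D_\theta$ is dense for almost every $\theta$. Since $H(\theta)\colon\mathcal D_\theta\to\ell^2$ is bounded and finitely supported sequences are dense in $\mathcal D_\theta$, essential selfadjointness follows. The resolvent of $\widetilde\cH$ acts fibrewise as that of $H(\theta)$, which gives the formula.
\end{proof}

For the rest of this section, $\Lambda\in W$ and $E\in[-1,1]$ are fixed and $A(\theta)\coloneqq H(\theta)-E$. Put $C_1\coloneqq1+\max\{|\Lambda'n|;\Lambda'\in W,n\in Q_L\}$. For $|\theta|\le C_1$ and $z\in\C$, $|z|\le1$, the blocks of $A$ satisfy
\begin{equation}\label{e:ker}
\|A(\theta+ze_1)_{nn'}\|\le C(1+|n'|)^2e^{-2\gamma|n-n'|}.
\end{equation}

\begin{definition}
A point $\theta\in\R^d$ is \emph{$(\beta,t)$-regular} if every tempered $u$ satisfies
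\[
|u(0)|\le e^t\|A(\theta)u\|_\beta+\tfrac12\|u\|_\beta.
\]
A site $n\in\Z^m$ is $(\beta,t)$-regular for $\theta$ if the point $\theta+\Lambda n$ is $(\beta,t)$-regular.
\end{definition}

Regularity persists when $\beta>0$ decreases or $t$ increases. The next lemma says that $A(\theta)$ is uniformly invertible on the regular sites.

\begin{lemma}\label{l:max}
Suppose that all sites outside $S\subseteq\Z^m$ are $(\beta,t)$-regular for $\theta$. Then, for tempered $u$ and $p\in\Z^m$,
\begin{equation}\label{e:max}
\|u\|_{\beta,p}\le2e^t\|A(\theta)u\|_{\beta,p}+\|1_Su\|_{\beta,p}.
\end{equation}
In particular, if $\rho\ge1$ and $v$ is supported on $(\beta,t)$-regular sites in $Q_\rho$, then
\begin{equation}\label{e:inv}
\|v\|\le2e^t(3\rho)^{m/2}\|A(\theta)v\|.
\end{equation}
\end{lemma}
\begin{proof}
The shift $u\mapsto u(\cdot+n)$ intertwines $A(\theta)$ and $A(\theta+\Lambda n)$. So for $n\notin S$ we have $|u(n)|\le e^t\|A(\theta)u\|_{\beta,n}+\frac12\|u\|_{\beta,n}$. As $e^{-\beta|n-p|}\|\cdot\|_{\beta,n}\le\|\cdot\|_{\beta,p}$, we obtain
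\[
\|u\|_{\beta,p}\le\max\big\{\|1_Su\|_{\beta,p},\ e^t\|A(\theta)u\|_{\beta,p}+\tfrac12\|u\|_{\beta,p}\big\},
\]
which gives \eqref{e:max}. If $S$ is the complement of the support of $v$, then \eqref{e:max} yields $|v(p)|\le2e^t\|A(\theta)v\|$ for each $p$. This implies \eqref{e:inv}.
\end{proof}

From now on, to an integer $r$ we associate $\rho\coloneqq r^{m+5}$ and the non-resonance condition
\begin{equation}\label{e:nr}
\|A(\theta)v\|\ge e^{-\rho/r}\|v\|\qquad\text{for all $v$ supported in }Q_\rho.
\end{equation}
The norm on the left is taken over all of $\Z^m$. A cluster of singular sites becomes regular on a larger scale if it is non-resonant and surrounded by regular sites.

\begin{proposition}\label{p:step}
Let $|\theta|\le C_1$, $\beta\in[\gamma/2,\gamma]$, $r$ large and $t\le r$. Suppose that the sites $r<|n|\le r^2\rho$ are $(\beta,t)$-regular for $\theta$ and that \eqref{e:nr} holds. Then $\theta$ is $(\beta-1/r,r^2\rho)$-regular.
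\end{proposition}
\begin{proof}
Write $A=A(\theta)$. For tempered $u$, put $F\coloneqq\|Au\|_{\beta-1/r}$, $U\coloneqq\|u\|_{\beta-1/r}$ and $M\coloneqq\max_{Q_r}|u|$. For $|p|=\rho$, inequality \eqref{e:max} with $S=Q_r\cup(\Z^m\setminus Q_{r^2\rho})$ gives
\[
\|u\|_{\beta,p}\le\Phi\coloneqq2e^{t+\rho}F+e^{-\beta(\rho-r)}M+e^{\rho-r\rho}U.
\]
The distance from $n'$ to $\{p\in\Z^m;|p|=\rho\}$ is $\Delta(n')\coloneqq\big||n'|-\rho\big|$. Hence $|u(n')|\le e^{\gamma\Delta(n')}\Phi$ for all $n'$.

Let $v\coloneqq1_{Q_\rho}u$. Then $Av=1_{Q_\rho}Au+w$, where
\[
w(n)=\sum_{n'}A_{nn'}\big(1_{Q_\rho}(n')-1_{Q_\rho}(n)\big)u(n').
\]
Only pairs with $|n-n'|\ge\Delta(n')$ contribute. By \eqref{e:ker},
\[
\sum_n|w(n)|\le C\sum_{n'}(1+|n'|)^2e^{-\gamma\Delta(n')/2}\Phi\le C\rho^{m+2}\Phi.
\]
Also $\|1_{Q_\rho}Au\|\le C\rho^me^\rho F$. Therefore \eqref{e:nr} gives
\[
M\le\|v\|\le Ce^{\rho/r}\rho^{m+2}\Phi.
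\]
For large $r$ the right-hand side is at most $\frac12e^{r^2\rho}F+\frac12M+\frac14U$. Since $|u(0)|\le M$, the claim follows.
\end{proof}

To show that \eqref{e:nr} rarely fails, we reduce to the singular cluster. We use Cartan's estimate \cite[Lecture 11]{Le} in the following form. Let $\tau_1\in\R$, $K\ge1$, and let $f$ be holomorphic near the disc $|z-\tau_1|\le6\delta$, with $|f|\le e^K$ on the disc and $|f(\tau_1)|\ge e^{-K}$. Then, with an absolute constant $C$,
\begin{equation}\label{e:cartan}
\meas\{\tau\in\R;|\tau-\tau_1|\le\delta,\ |f(\tau)|\le e^{-Y}\}\le C\delta e^{-Y/(2K)}\qquad(Y>0).
\end{equation}

\begin{proposition}\label{p:cartan}
Let $|\theta|\le C_1$, $r$ large, $t\le r$, $\rho^{m+5}\le e^t$ and $\delta\coloneqq e^{-3t}$. Suppose that the sites $r<|n|\le\rho$ are $(\gamma/2,t)$-regular for $\theta$. Suppose also that, for some $\tau_1\in[-\delta,\delta]$, all sites of $Q_\rho$ are $(\gamma/2,r)$-regular for $\theta+\tau_1e_1$. Then the set of $\tau\in[-\delta,\delta]$ such that \eqref{e:nr} fails at $\theta+\tau e_1$ has measure at most $\delta e^{-2r^2}$.
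\end{proposition}
\begin{proof}
Let $G(z)$ be the restriction of the matrix $A(\theta+ze_1)^2$ to $Q_\rho\times Q_\rho$. It is a polynomial in $z$, and $\langle G(\tau)v,v\rangle=\|A(\theta+\tau e_1)v\|^2$ for real $\tau$. By \eqref{e:ker}, $\|G(z)\|\le C\rho^4$ for $|z|\le1$, and hence $\|G(z)-G(0)\|\le C\rho^4|z|$.

Write $G$ in block form with respect to $N\coloneqq Q_r$ and $R\coloneqq Q_\rho\setminus Q_r$. By \eqref{e:inv}, $G_{RR}(0)\ge\frac14e^{-2t}(3\rho)^{-m}$. As $\rho^{m+5}\le e^t$, a Neumann series gives $\|G_{RR}(z)^{-1}\|\le e^{3t}$ for $|z|\le13\delta$. The \emph{fibre-homogenised matrix} of the cluster,
\[
G^{\rm hom}(z)\coloneqq G_{NN}(z)-G_{NR}(z)G_{RR}(z)^{-1}G_{RN}(z),
\]
is thus holomorphic near this disc, with norm at most $e^{5r}$ on it. Its size is $M\coloneqq q(2r+1)^m$. For real $\tau$ it has the variational characterisation (compare \cite[Section 4]{CW})
\begin{equation}\label{e:var}
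\langle G^{\rm hom}(\tau)w,w\rangle=\min\{\langle G(\tau)v,v\rangle;\,v_N=w\}.
\end{equation}
Let $f\coloneqq\det G^{\rm hom}$ and $K\coloneqq5rM$, so that $|f|\le e^K$. By \eqref{e:inv} and \eqref{e:var}, $G^{\rm hom}(\tau_1)\ge e^{-3r}$. Hence $f(\tau_1)\ge e^{-K}$.

Suppose now that $|\tau|\le\delta$ and $\|A(\theta+\tau e_1)v\|<e^{-\rho/r}\|v\|$ for some $v$ supported in $Q_\rho$. Then
\[
\|v_R\|\le e^{3t/2}\|A(\theta+\tau e_1)v_R\|\le e^{3t/2}\big(e^{-\rho/r}\|v\|+C\rho^2\|v_N\|\big),
\]
so $\|v\|\le e^{3r}\|v_N\|$. By \eqref{e:var}, the non-negative matrix $G^{\rm hom}(\tau)$ has an eigenvalue not exceeding $e^{6r-2\rho/r}$. Thus $|f(\tau)|\le e^{6r-2\rho/r+K}\le e^{-\rho/r}$. Apply \eqref{e:cartan} with $2\delta$ in place of $\delta$ and $Y=\rho/r=r^{m+4}$. Such $\tau$ form a set of measure at most $C\delta e^{-cr^3}\le\delta e^{-2r^2}$.
\end{proof}

\section{Elimination of resonances and iteration over scales}\label{s:iter}

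This section combines Propositions \ref{p:step} and \ref{p:cartan} into the following statement. By a \emph{line} we mean a line in $\R^d$ parallel to $e_1$.

\begin{theorem}\label{t:iter}
There is an integer $\kappa\ge3$ with the following property. Let $\ell$ be a large integer and $\ell_k\coloneqq\ell^{\kappa^k}$. Then there are $E_0\in(0,1)$ and $W_\ell\subseteq W$ with $\meas(W\setminus W_\ell)\le1/\ell$ such that, for $\Lambda\in W_\ell$ and $k\ge1$, there are Borel sets $D_k\subseteq\R^d$ and $X_k(\Lambda,E)\subseteq\R^d$, $|E|<E_0$, satisfying:
\begin{enumerate}
\item\label{i1} every $\theta\notin X_k(\Lambda,E)$ is $(\gamma/2,\ell_k)$-regular at energy $E$;
\item\label{i2} $X_k(\Lambda,E)$ meets every line in a set of length at most $\eta_k\coloneqq\exp(-\ell_{k-1}^2)$;
\item\label{i3} $\meas D_k\le e^{-\ell_{k-1}}$, and if $\theta\notin D_k$, $|E|<E_0$ and $\ell_{k+1}\le|n|<\ell_{k+2}$, then at least one of $Q_{|n|/4}$ and $n+Q_{|n|/4}$ consists of $(\gamma/2,\ell_k)$-regular sites for $\theta$.
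\end{enumerate}
\end{theorem}

We need some real algebraic geometry. A set has \emph{complexity} $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. The complexity of a function is that of its graph. In the following facts, $C$ depends only on the number of variables and on the length of the formula involved.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} A set defined from sets of complexity $B$ by a first-order formula has complexity $B^C$ \cite[Chapter 14]{BPR}.
\item\label{S2} The boundary of a semi-algebraic subset of $\R^p$ has dimension less than $p$. Projections do not increase dimension. A semi-algebraic set whose fibres over $\R^l$ have dimension at most $e$ has dimension at most $l+e$. Semi-algebraic functions are differentiable outside a set of lower dimension \cite{BCR}.
\item\label{S3} If $Z\subseteq\R^p$ has complexity $B$ and dimension less than $p$, then its $h$-neighbourhood meets any cube of radius $\varrho$ in a set of measure at most $B^Ch\varrho^{p-1}$. Indeed, $Z$ lies in the zero set of a non-zero polynomial of degree at most $B^2$, and \cite{Wo} applies.
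\end{enumerate}
Two consequences will be used. First, the domain of a function of one variable of complexity $B$ splits into $B^C$ points and intervals on which the function is monotone. So if $|f|\le1$, then $\int|f'|\le B^C$. Second, a subset of a fixed cube that has complexity $B$ and contains no cube of radius $h$ has measure at most $B^Ch$, since it lies within distance $h$ of its boundary.

The next lemma is a version of the steep-plane lemma of \cite{BG,Bo}.

\begin{lemma}\label{l:steep}
Let $l\ge0$, let $V\subseteq\R^d\times\R^l$ be a cube, and let $S\subseteq W\times V$ have complexity $B$ and measure at most $\eta>0$. For $r\ge1$ there is $\Omega\subseteq W$ of complexity $B^C$ with $\meas\Omega\le B^C/r$, such that for all $n\in\Z^m$ with $|n|\ge r$ the set
\[
S^n\coloneqq\{(\Lambda,y);\Lambda\notin\Omega,\ (\Lambda,\Lambda n,y)\in S\}
\]
has complexity $B^C$ and measure at most $B^C\eta^c$. Here $C,c$ depend only on $W$, $V$ and the dimensions.
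\end{lemma}
\begin{proof}
We may assume $\eta<1$. Put $p\coloneqq dm$, $e\coloneqq d+l$, $\varrho\coloneqq\eta^{1/(p+e)}$ and $h\coloneqq\varrho/r$. Let $S_\Lambda\subseteq V$ be the section of $S$ at $\Lambda$, which is empty if $\Lambda\notin W$. By \ref{S1}--\ref{S3} we can fix $\sigma=B^{-C}$ so that the closed $\sigma\varrho$-neighbourhood of each $\partial S_\Lambda$ meets each cube of radius $\varrho$ in measure at most $\varrho^e/2$.

Call $z\in S_\Lambda$ \emph{unstable} if $\dist(z,S_{\Lambda'})>\sigma\varrho$ for some $\Lambda'$ with $|\Lambda'-\Lambda|\le h$. Let $\Omega$ be the set of $\Lambda$ that have an unstable point. For $\Lambda\in\Omega$, let $z(\Lambda)\in\overline{S_\Lambda}$ be the lexicographically least point in the closure of the set of unstable points. By \ref{S1}, $\Omega$ and $z$ have complexity $B^C$.

Let $\Omega'$ consist of the interior points of $\Omega$ at which $z$ is differentiable with all partial derivatives bounded by $\sigma r/(2p)$. Integration along the coordinate directions gives $\int_\Omega|\partial_iz|\le B^C$. Hence $\meas(\Omega\setminus\Omega')\le B^C/r$. If $\Omega'$ contained a cube of radius $h$ with centre $\Lambda$, then
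\[
\dist(z(\Lambda),S_{\Lambda'})\le|z(\Lambda)-z(\Lambda')|\le\sigma\varrho/2\qquad(|\Lambda'-\Lambda|\le h).
\]
This is impossible, since $z(\Lambda)$ is a limit of unstable points. So $\meas\Omega'\le B^Ch$, and $\meas\Omega\le B^C/r$.

It remains to show that $S^n$ contains no cube of radius $2\varrho$, for then $\meas S^n\le B^C\varrho$. Suppose that it contains one, with centre $(\Lambda_1,y_1)$. By Fubini's theorem there is $\Lambda_0$ with $|\Lambda_0-\Lambda_1|\le\varrho$ and $\meas S_{\Lambda_0}\le\eta(2\varrho)^{-p}\le\varrho^e/2$. If $|\Lambda-\Lambda_0|\le h$ and $|y-y_1|\le\varrho$, then $(\Lambda n,y)\in S_\Lambda$ and $\Lambda\notin\Omega$. Therefore $(\Lambda n,y)$ is within $\sigma\varrho$ of $S_{\Lambda_0}$. As $h|n|\ge\varrho$, these points cover a cube of radius $\varrho$ in $\R^e$. This gives $(2\varrho)^e\le\varrho^e/2+\varrho^e/2$, a contradiction.
\end{proof}

\begin{proposition}\label{p:elim}
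Let $X(\Lambda,E)\subseteq[-C_1,C_1]^d$, for $\Lambda\in W$ and $|E|\le1$, be the sections of a set of complexity $B$. For $\eta\in(0,1)$, let $X^\eta(\Lambda,E)$ be the closed $\eta$-neighbourhood of $\partial X(\Lambda,E)$. Put $J\coloneqq d+2$. There are constants $C_2,c$ such that the following hold.
\begin{enumerate}
\item\label{el1} Let $1\le r_j\le r_j'$ for $j=1,\dots,J$. Consider the $\Lambda$ for which there are $E$, $|\theta|\le C_1$ and $n_j\in\Z^m$ with $r_j\le|n_j|\le r_j'$ and $\theta+\Lambda n_j\in X^\eta(\Lambda,E)$ for all $j$. They form a set of measure at most
\[
B^{C_2}\Big(\sum_{j=1}^J\frac{(r_1'\cdots r_{j-1}')^m}{r_j}+(r_1'\cdots r_J')^m\eta^c\Big).
\]
\item\label{el2} For $r\ge1$ there is $\Omega\subseteq W$ with $\meas\Omega\le B^{C_2}/r$ such that, for all $|n|\ge r$,
\[
\meas\{(\Lambda,\theta);\Lambda\in W\setminus\Omega,\ \exists E\colon\theta,\,\theta+\Lambda n\in X^\eta(\Lambda,E)\}\le B^{C_2}\eta^c.
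\]
\end{enumerate}
\end{proposition}
\begin{proof}
For \ref{el1}, let $S$ be the bounded set of all $(\Lambda,x_1,\dots,x_J)$ such that, for some $E$ and $|\theta|\le C_1$, every $\theta+x_j$ lies in $X^\eta(\Lambda,E)$. Each section $S_\Lambda$ lies within $\eta$ of the set defined in the same way with $\partial X$ in place of $X^\eta$. By \ref{S2}, the latter has dimension at most $d+1+J(d-1)=Jd-1$. So $\meas S\le B^C\eta$, by \ref{S1} and \ref{S3}.

Apply Lemma \ref{l:steep} to $S$ with $r=r_1$, substituting $x_1=\Lambda n_1$. Apply it to each $S^{n_1}$ with $r=r_2$, substituting $x_2=\Lambda n_2$, and continue for $J$ steps. Step $j$ produces at most $C(r_1'\cdots r_{j-1}')^m$ exceptional sets, each of measure at most $B^C/r_j$. A frequency as in \ref{el1} belongs to one of these or to one of the final sets $S^{n_1\dots n_J}\subseteq W$. Each final set has measure at most $B^C\eta^c$.

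For \ref{el2}, the set $\bigcup_E\partial X(\Lambda,E)\times\partial X(\Lambda,E)$ has dimension at most $2d-1$. Hence $\{(\Lambda,x,\theta);\exists E\colon\theta,\theta+x\in X^\eta(\Lambda,E)\}$ has measure at most $B^C\eta$. Now apply Lemma \ref{l:steep} once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iter}]
Fix an integer $b\ge(2m+2)C_2+2m(m+7)+2$ and put $\kappa\coloneqq b^{J+1}$. We take $\ell$ large after this choice. Since neighbouring scales are fixed powers of each other, any fixed power of $\ell_{k+2}$ is negligible compared with $e^{\ell_{k-2}}$.

\emph{Construction.} For $k=1,2$, put
\[
\delta_k\coloneqq e^{-\ell_k/3},\qquad X_k\coloneqq\{\theta;N_{\delta_k}(\theta)\cap Q_L\ne\emptyset\},\qquad E_0\coloneqq\delta_2^2/(4C_0).
\]
Then $X_2\subseteq X_1\subseteq[-C_1,C_1]^d$. For $k\ge2$, put $r_j\coloneqq\ell_k^{b^j}$ and $r_j'\coloneqq r_j^{m+7}\le\ell_{k+1}$, $j=1,\dots,J$. Let $Y_j$ be the set of $\theta\in X_1$ such that
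\[
\theta+\Lambda n\notin X_{k-1}\qquad(r_j<|n|\le r_j').
\]
We obtain $X_{k+1}$ from $X_1$ by removing, for every $j$, the points of $Y_j$ at which \eqref{e:nr} holds with $r=r_j$. This defines $X_k=X_k(\Lambda,E)$ for all $\Lambda\in W$ and $|E|<E_0$; for other $E$ we take it to be empty.

Condition \eqref{e:nr} says that a Hermitian matrix $G$ of size $q(2\rho+1)^m$, whose entries are polynomials of degree at most four in $(\Lambda,E,\theta)$, is non-negative. Equivalently, all coefficients of $z\mapsto\det(z+G)$ are non-negative. So the complexity $B_k$ of $X_k$, in the variables $(\Lambda,E,\theta)$, satisfies $B_{k+1}\le C\ell_{k+1}^mB_{k-1}$. By induction, $B_k\le\ell_k^{2m+2}$.

\emph{Proof of \ref{i1}.} Put $\gamma_1=\gamma_2\coloneqq\gamma$ and $\gamma_{k+1}\coloneqq\gamma_k-1/\ell_k$ for $k\ge2$, so that $\gamma_k\ge\gamma/2$. We claim that points outside $X_k$ are $(\gamma_k,\ell_k)$-regular. For $k=1,2$ this follows from Hypothesis \ref{hyp} \ref{h3}, because $C_0\delta_k^{-2}\le e^{\ell_k}$ and $C_0\delta_k^{-2}|E|\le\frac14$. For $k\ge2$, a point outside $X_{k+1}$ either lies outside $X_1$, or satisfies the assumptions of Proposition \ref{p:step} with $\beta=\gamma_k$, $t=\ell_{k-1}$ and some $r=r_j$. In both cases it is $(\gamma_{k+1},\ell_{k+1})$-regular.

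\emph{Proof of \ref{i2}.} For each $k\ge2$, remove from $W$ the frequencies described in Proposition \ref{p:elim} \ref{el1}, applied to $X_{k-1}$, $\eta_{k-1}$ and the radii $r_j,r_j'$ above. By the choice of $b$,
\[
B_{k-1}^{C_2}\frac{(r_1'\cdots r_{j-1}')^m}{r_j}\le\ell_k^{(2m+2)C_2+2m(m+7)b^{j-1}-b^j}\le\ell_k^{-2}.
\]
So the removed set has measure at most $1/\ell_k$.

Let $\Lambda$ be a remaining frequency. We prove \ref{i2} for all $|E|<E_0$ by induction. For $k=1,2$ it holds because $C\delta_k\le\eta_k$. Note that \ref{i2} at level $k$ implies
\begin{equation}\label{e:thin}
X_k(\Lambda,E)\subseteq X_k^{\eta_k}(\Lambda,E).
\end{equation}
Assume \ref{i2} at levels $k-1$ and $k$. By \eqref{e:thin} at level $k-1$ and the choice of $\Lambda$, the sets $Y_1,\dots,Y_J$ cover $X_1$. Fix a line and an index $j$, and put $r\coloneqq r_j$, $t\coloneqq\ell_{k-1}$, $\delta\coloneqq e^{-3t}$. Cover the part of $Y_j$ on the line by at most $C/\delta$ segments of radius $\delta$ with centres $\theta\in Y_j$. For such a centre,
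\[
\meas\{\tau;\ \theta+\tau e_1+\Lambda n\in X_k\text{ for some }n\in Q_\rho\}\le(3\rho)^m\eta_k<\delta.
\]
Together with \ref{i1}, this provides the point $\tau_1$ required in Proposition \ref{p:cartan}. At every point of $X_{k+1}\cap Y_j$ condition \eqref{e:nr} fails. Hence these points have total length at most $Ce^{-2r_j^2}$ on the line. The sum over $j$ is at most $\eta_{k+1}$.

\emph{Proof of \ref{i3}.} Let $D_k=D_k(\Lambda)$ be the set of $\theta$ such that $\theta+\Lambda p$ and $\theta+\Lambda p'$ both lie in $X_k^{\eta_k}(\Lambda,E)$, for some $E$ and some $p,p'\in Q_{2\ell_{k+2}}$ with $|p-p'|\ge\ell_{k+1}/2$. Proposition \ref{p:elim} \ref{el2} with $r=\ell_{k+1}/2$ gives a set $\Omega_k$ with $\meas\Omega_k\le2\ell_k^{-2}$ and
\[
\int_{W\setminus\Omega_k}\meas D_k(\Lambda)\,d\Lambda\le C\ell_{k+2}^{2m}B_k^{C_2}\eta_k^c\le e^{-2\ell_{k-1}}.
\]
For each $k\ge1$, remove $\Omega_k$ and those $\Lambda\notin\Omega_k$ with $\meas D_k(\Lambda)>e^{-\ell_{k-1}}$. The latter form a set of measure at most $e^{-\ell_{k-1}}$. Call the remaining set $W_\ell$. The total measure removed is at most $1/\ell$, and \ref{i3} follows from \ref{i1} and \eqref{e:thin}.
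\end{proof}

\section{Properties of the Bloch waves and proof of the abstract theorem}\label{s:bloch}

The sets $W_\ell$ cover $W$ up to a null set. To prove Theorem \ref{t:main} we may therefore fix $\ell$ and $\Lambda\in W_\ell$, and take $I=(-E_0,E_0)$ from Theorem \ref{t:iter}. We begin with localisation in the fibres. The use of generalised eigenprojections in the following proof is as in \cite{GeKl}.

\begin{proposition}\label{p:loc}
For almost every $\theta$, the spectrum of $H(\theta)$ in $I$ is pure point, and all corresponding eigenvectors decay exponentially. If $\ell_{k+1}\le|n|<\ell_{k+2}$, then for almost every $\theta\notin D_k$ and all Borel functions $F$ with $|F|\le1_I$,
\begin{equation}\label{e:corr}
\|F(H(\theta))_{n0}\|\le Ce^{-\gamma|n|/10}.
\end{equation}
\end{proposition}
\begin{proof}
Consider the matrix-valued measures $\mu_{nn'}(Z)\coloneqq1_Z(H(\theta))_{nn'}$ and the scalar measure $\mu\coloneqq\sum_n(1+|n|)^{-2m}\tr\mu_{nn}$, whose mass is at most $C$. For $\mu$-almost every $E$, the densities $P_E(n,n')\coloneqq d\mu_{nn'}/d\mu$ form a non-negative Hermitian kernel with $\sum_n(1+|n|)^{-2m}\tr P_E(n,n)=1$. Thus $P_E\ne0$ and
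\[
\|P_E(n,n')\|\le(1+|n|)^m(1+|n'|)^m.
\]
For bounded $Z$ we have $\sum_pH(\theta)_{np}\mu_{pn'}(Z)=\int_ZE\,d\mu_{nn'}$. So, for $\mu$-almost every $E$, the columns of $P_E$ are tempered solutions of $H(\theta)u=Eu$.

If $u$ is any tempered solution and all sites of a set $Q$ are $(\gamma/2,\ell_k)$-regular, then \eqref{e:max} gives
\begin{equation}\label{e:sol}
|u(p)|\le\sup_{n'\notin Q}e^{-\gamma|n'-p|/2}|u(n')|\qquad(p\in\Z^m).
\end{equation}
Let $\theta\notin D_k$ and $E\in I$. If $n+Q_{|n|/4}$ consists of regular sites, apply \eqref{e:sol} to the columns of $P_E(\cdot,0)$ with $p=n$. Otherwise $Q_{|n|/4}$ does, by Theorem \ref{t:iter} \ref{i3}, and we apply it to the columns of $P_E(\cdot,n)$ with $p=0$. Either way $\|P_E(n,0)\|\le Ce^{-\gamma|n|/10}$. Integration gives \eqref{e:corr}.

By the Borel--Cantelli lemma, almost every $\theta$ lies in only finitely many $D_k$. For such $\theta$, let $u$ be a tempered solution with $E\in I$ and $u(p)\ne0$ for some $p$. For large $|n|$, with $k$ determined by $\ell_{k+1}\le|n|<\ell_{k+2}$, inequality \eqref{e:sol} shows that $Q_{|n|/4}$ cannot consist of regular sites. So $n+Q_{|n|/4}$ does, and $u(n)=O(e^{-\gamma|n|/10})$. It follows that $\mu$-almost every $E\in I$ is an eigenvalue. As there are only countably many eigenvalues, $\mu$ is pure point on $I$.
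\end{proof}

We call $(\theta,E,\psi)$ a \emph{Bloch triple} if $E\in I$, $\psi$ is an exponentially decaying unit vector and $H(\theta)\psi=E\psi$. Its \emph{velocity} is $\langle\partial_1H(\theta)\psi,\psi\rangle$. The following result is what excludes singular spectrum.

\begin{proposition}\label{p:vel}
On every line, the points $\theta$ that belong to a Bloch triple with zero velocity form a set of length zero.
\end{proposition}
\begin{proof}
Write the line as $\theta^0+\tau e_1$, and abbreviate $H(\theta^0+\tau e_1)$ to $H(\tau)$. It suffices to fix $M\in\N$ and to consider triples of zero velocity with $|\tau|\le M$ and $|\psi(n)|\le Me^{-|n|/M}$. In this proof we put
\[
\rho\coloneqq\ell_k^2,\qquad\ep\coloneqq e^{-4\ell_k},
\]
and let $k\to\infty$. Let $w$ be the normalised restriction of $\psi$ to $Q_\rho$. Once $k$ is large, depending only on $M$ and the line,
\begin{equation}\label{e:quasi}
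\|(H(\tau)-E)w\|\le\ep,\qquad|\langle H'(\tau)w,w\rangle|\le\ep.
\end{equation}

Let $T(\tau)$ be the restriction of $H(\tau)$ to $Q_\rho\times Q_\rho$, and let $\lambda_j(\tau)$ be its ordered eigenvalues. By Descartes' rule, which is exact for polynomials with real roots, the number of eigenvalues above $z$ is determined by the signs of $\det(z-T(\tau))$ and its $z$-derivatives. So each $\lambda_j$ has complexity $\rho^C$, by \ref{S1}. Define
\[
S_j\coloneqq T-\lambda_j,\qquad U_j\coloneqq\ep(S_j-\i\ep)^{-1}.
\]
The real and imaginary parts of the entries of $U_j$ are bounded by one. By Cramer's rule they have complexity $\rho^C$. Hence $\int_{-M}^M\|U_j'\|\,d\tau\le\rho^C$. After discarding a set of $\tau$ of measure at most $\rho^C\ep^{1/2}$, we may assume that all $\lambda_j$ are differentiable at $\tau$ and that $\|U_j'(\tau)\|\le\ep^{-1/2}$ for all $j$.

By \eqref{e:quasi} there is $j$ with $|\lambda_j(\tau)-E|\le\ep$, and then $\|S_jw\|\le2\ep$. From
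\[
S_j'=-\ep^{-1}(S_j-\i\ep)U_j'(S_j-\i\ep)
\]
we infer that
\[
|\langle S_j'w,w\rangle|\le\ep^{-1}\|U_j'\|\big(\|S_jw\|^2+\ep^2\big)\le5\ep^{1/2}.
\]
With \eqref{e:quasi}, this gives $|\lambda_j'(\tau)|\le6\ep^{1/2}$.

The subset of $[-M,M]$ where $\lambda_j$ is differentiable and satisfies this inequality has at most $\rho^C$ components. On each of them $\lambda_j$ varies by at most $12M\ep^{1/2}$. Consequently there is a set $\mathcal E\subseteq I$ of at most $\rho^C$ points such that the energy of each remaining triple is within $14M\ep^{1/2}$ of some $E_*\in\mathcal E$. Then
\[
\|(H(\tau)-E_*)w\|\le15Me^{-2\ell_k}.
\]
For large $k$ this is incompatible with \eqref{e:inv} for $t=\ell_k$. Thus $\theta^0+\tau e_1+\Lambda n\in X_k(\Lambda,E_*)$ for some $n\in Q_\rho$. By Theorem \ref{t:iter} \ref{i2}, the set of all $\tau$ under consideration has outer measure at most $\rho^C(\ep^{1/2}+\eta_k)$. This tends to zero.
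\end{proof}

\begin{proposition}\label{p:branch}
The following hold.
\begin{enumerate}
\item\label{b1} There are countably many Lipschitz functions $E_j\colon\R^d\to\R$ such that every Bloch triple satisfies $E=E_j(\theta)$ for some $j$.
\item\label{b2} Let $Z\subseteq I$ be a Lebesgue null set. On every line, the points $\theta$ that belong to a Bloch triple with $E\in Z$ form a set of length zero.
\end{enumerate}
\end{proposition}
\begin{proof}
With the norm $\|(1+|n|)^2\psi(n)\|$ on the third component, the Bloch triples form a separable metric space. Since $H$ is Hermitian and quadratic in $\theta$, any two triples satisfy
\[
(E'-E)\langle\psi',\psi\rangle=(\theta'-\theta)\cdot\big\langle\nabla H\big(\tfrac{\theta+\theta'}2\big)\psi',\psi\big\rangle.
\]
So each triple has a neighbourhood in which $|E'-E|\le K|\theta'-\theta|$ for some $K$. Countably many such neighbourhoods cover the space. On each, $E$ is a Lipschitz function of $\theta$, and extending these functions to $\R^d$ proves \ref{b1}.

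Now keep $\theta$ on a fixed line. By the same identity, each triple with non-zero velocity has a neighbourhood in which $|\theta'-\theta|\le K|E'-E|$. There the points $\theta$ with $E\in Z$ form a Lipschitz image of a subset of $Z$, hence a null set. A countable cover and Proposition \ref{p:vel} give \ref{b2}.
\end{proof}

The argument for transport below is modelled on the periodic case \cite{AK}. For its connection with localisation of the dual operator in one dimension, see \cite{GeKa}.

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Part \ref{m2}.} The set of $\theta$ belonging to a triple with zero velocity is a countable union of compact sets, as one sees by imposing $|\theta|\le M$, $|E|\le E_0-1/M$ and $|\psi(n)|\le Me^{-|n|/M}$. It is therefore a null set, by Proposition \ref{p:vel} and Fubini's theorem. The remaining assertions are in Proposition \ref{p:loc}.

\emph{Part \ref{m1}.} Let $f\in[L^2(\R^d)]^q$ have a bounded, compactly supported Fourier transform $\hat f=\mathcal Ff$. We claim that, for every $\phi$ and every bounded Borel function $F$ vanishing outside $I$,
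\begin{equation}\label{e:exp}
F(\cH_\phi)f=\sum_{n\in\Z^m}e^{\i n\cdot(\phi+\Lambda^Tx)}\,\mathcal F^{-1}\big[F(H(\cdot))_{n0}\hat f\,\big].
\end{equation}
By \eqref{e:corr} and Theorem \ref{t:iter} \ref{i3}, for $\ell_{k+1}\le|n|<\ell_{k+2}$ the $n$-th term has $L^2$ norm at most
\begin{equation}\label{e:sum}
C_f\|F\|_\infty\big(e^{-\gamma|n|/10}+e^{-\ell_{k-1}/2}\big).
\end{equation}
This is summable in $n$, because $\ell_{k-1}>|n|^{1/\kappa^3}$. Let first $F\in C_c(I)$. Then both sides of \eqref{e:exp} are continuous $L^2$-valued functions of $\phi$. They have the same Fourier coefficients, by Lemma \ref{l:dual} applied to $g(\phi,x)=f(x)$. So they agree for every $\phi$. By \eqref{e:sum}, the identity is preserved under bounded pointwise limits in $F$, which proves the claim.

Let $Z\subseteq I$ be a Borel null set. The set of $\theta$ with $1_Z(H(\theta))\ne0$ is measurable. It is a null set by Propositions \ref{p:loc} and \ref{p:branch} \ref{b2} and Fubini's theorem. Now \eqref{e:exp} gives $1_Z(\cH_\phi)f=0$ for a dense set of $f$. Hence $1_Z(\cH_\phi)=0$ for every $\phi$, as required.

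\emph{Part \ref{m3}.} The vectors satisfying \eqref{e:ball} form a closed subspace, and $0$ is not an eigenvalue of $\cH_\phi$. It thus suffices to treat $1_{[\ep,E_0)}(\cH_\phi)f$, with $\ep>0$ and $f$ as above. Use \eqref{e:exp} with $F_t(E)\coloneqq e^{-\i t\sqrt E}1_{[\ep,E_0)}(E)$. The series converges uniformly in $t$, so we need only consider one $n$, and its unimodular factor can be ignored.

Let $\Pi_j(\theta)\coloneqq1_{\{E_j(\theta)\}}(H(\theta))$ if $E_j(\theta)$ lies in $[\ep,E_0)$ and differs from all $E_i(\theta)$, $i<j$. Otherwise let $\Pi_j(\theta)\coloneqq0$. These projections are measurable in $\theta$ and mutually orthogonal. By Propositions \ref{p:loc} and \ref{p:branch} \ref{b1},
\[
F_t(H(\theta))_{n0}\hat f(\theta)=\sum_je^{-\i t\omega_j(\theta)}g_j(\theta),\qquad g_j\coloneqq(\Pi_j)_{n0}\hat f,\quad\omega_j\coloneqq\max\{E_j,\ep\}^{1/2}.
\]
By orthogonality and dominated convergence, this series too converges in $L^2$ uniformly in $t$. We are left with $u_t\coloneqq\mathcal F^{-1}[e^{-\i t\omega_j}g_j]$ for one $j$.

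On each line, the critical values of the Lipschitz function $E_j$ form a null set. So Proposition \ref{p:branch} \ref{b2} and Fubini's theorem show that $\partial_1\omega_j\ne0$ almost everywhere on $\{g_j\ne0\}$. For $\zeta\in\R$, as $|t|\to\infty$,
\begin{align*}
\int e^{\i\zeta x_1/t}|u_t|^2dx&=\int e^{\i t(\omega_j(\theta+\zeta e_1/t)-\omega_j(\theta))}\,g_j(\theta)\cdot\overline{g_j(\theta+\zeta e_1/t)}\,d\theta\\
&\to\int e^{\i\zeta\partial_1\omega_j}|g_j|^2d\theta.
\end{align*}
L\'evy's continuity theorem now gives
\[
\limsup_{|t|\to\infty}\int_{|x_1|\le\sigma|t|}|u_t|^2dx\le\int_{|\partial_1\omega_j|\le\sigma}|g_j|^2d\theta,
\]
and the right-hand side tends to zero with $\sigma$.
\end{proof}

\section{Application to second-order PDE systems with quasi-periodic coefficients}\label{s:sys}

We now apply Theorem \ref{t:main} to the quasi-periodic version of the operator class of \cite{BiSu}. Let $b(\xi)=\sum_{j=1}^d\xi_jb_j$, where the $b_j$ are constant $q'\times q$ matrices and $b(\xi)$ is injective for real $\xi\ne0$. Let $a$ and $s$ be real-analytic functions on $\T^m$ with values in the positive definite Hermitian matrices of sizes $q'$ and $q$. The wave equation $s\,\partial_t^2u+b(D)^*a\,b(D)u=0$ corresponds to
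\begin{equation}\label{e:sys}
\cH_\phi=s^{-1/2}b(D)^*a\,b(D)s^{-1/2},
\end{equation}
with all coefficients evaluated at $\phi+\Lambda^Tx$. The gradient gives acoustics, and the symmetrised gradient gives linear elasticity.

\begin{theorem}\label{t:sys}
For almost every $\Lambda\in\R^{d\times m}$ there is $E_0>0$ such that, for every $\phi\in\T^m$, the operator \eqref{e:sys} has purely absolutely continuous spectrum in $[0,E_0)$. Its spectrum has positive measure in $[0,E)$ for every $E>0$, and parts \ref{m2} and \ref{m3} of Theorem \ref{t:main} hold.
\end{theorem}

\begin{remark}
By scaling, the operator with rapidly oscillating coefficients, evaluated at $\phi+\Lambda^Tx/\ep$, has purely absolutely continuous spectrum in $[0,E_0\ep^{-2})$ for every $\ep>0$.
\end{remark}

We verify Hypothesis \ref{hyp} \ref{h3} with the inner product
\[
\langle u,v\rangle_*\coloneqq\sum_ne^{-4\gamma|n|}u(n)\cdot\overline{v(n)}
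\]
and its norm $\|\cdot\|_*$. In this section and the next, constants may depend on the coefficients and on $\gamma$, but not on $\theta$, $\Lambda$, $\delta$ or $L$. For tempered $u$,
\begin{equation}\label{e:norms}
|u(0)|\le\|u\|_*\le C\|u\|_\gamma,\qquad\|1_{\Z^m\setminus Q_L}u\|_*\le Ce^{-\gamma L/2}\|u\|_\gamma.
\end{equation}
In a fibre, $D$ acts as multiplication by $\xi_n\coloneqq\theta+\Lambda n$, and so commutes with the weight. An analytic coefficient $g$ acts by convolution with its Fourier coefficients; we denote this operator by $g$ as well. Conjugation by $e^{-2\gamma|n|}$ changes it by an operator of $\ell^2$ norm at most $\sum_j\|\hat g(j)\|(e^{2\gamma|j|}-1)$, which tends to zero with $\gamma$. Hence, given finitely many positive definite analytic $g$, for all small $\gamma$ we have
\begin{equation}\label{e:coer}
\Re\langle gu,u\rangle_*\ge c\|u\|_*^2,\qquad\|gu\|_*\le C\|u\|_*,\qquad\|gu\|_\gamma\le C\|u\|_\gamma.
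\end{equation}

\begin{lemma}\label{l:crit}
Suppose that $s^{\pm1/2}$ satisfy \eqref{e:coer}. Suppose also that, for all $\delta\in(0,1]$ and tempered $u$, the sequence $v\coloneqq s^{-1/2}u$ satisfies
\begin{equation}\label{e:split}
\|v\|_*\le C\big(\|1_{N_\delta(\theta)}v\|_*+\delta^{-2}\|H(\theta)u\|_*\big).
\end{equation}
Then Hypothesis \ref{hyp} \ref{h3} holds for some $C_0$ and $L$.
\end{lemma}
\begin{proof}
If $Q_L\subseteq R_\delta(\theta)$, then \eqref{e:norms}--\eqref{e:split} give
\[
|u(0)|\le C\|v\|_*\le Ce^{-\gamma L/2}\|u\|_\gamma+C\delta^{-2}\|H(\theta)u\|_\gamma.
\]
Choose $L$ with $Ce^{-\gamma L/2}\le\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sys}]
The functions $s^{\pm1/2}$ are analytic, and each derivative falling on a coefficient produces a factor linear in $\Lambda$. So Hypothesis \ref{hyp} \ref{h1} holds for small $\gamma$, and \ref{h2} is clear. Fix $\gamma$ so that \eqref{e:coer} also holds for $a$ and $s^{\pm1/2}$.

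For tempered $u$ and $v=s^{-1/2}u$, we have $b(\xi_n)^*a\,b(\xi_n)v=s^{1/2}H(\theta)u$. Test this with $v$ in $\langle\cdot,\cdot\rangle_*$. Since $|b(\xi_n)z|\ge c\delta|z|$ for $n\in R_\delta(\theta)$, we obtain
\[
\delta^2\|1_{R_\delta(\theta)}v\|_*^2\le C\|b(\xi_n)v\|_*^2\le C\|H(\theta)u\|_*\|v\|_*.
\]
By Young's inequality, $\|1_{R_\delta(\theta)}v\|_*\le\frac12\|v\|_*+C\delta^{-2}\|H(\theta)u\|_*$, and \eqref{e:split} follows. Thus Theorem \ref{t:main} applies on every cube $W$.

Finally, take $0\ne\chi\in[C_c^\infty(\R^d)]^q$. The Rayleigh quotient of $s^{1/2}\chi(\ep\,\cdot)$ is $O(\ep^2)$, so $1_{[0,E)}(\cH_\phi)\ne0$ for all $E>0$. By absolute continuity, the spectrum in $[0,E)$ cannot be a null set.
\end{proof}

\section{Application to the Maxwell system}\label{s:max}

Let $d=3$, and let the permittivity $\ep$ and the permeability $\mu$ be real-analytic functions on $\T^m$ with values in the positive definite Hermitian $3\times3$ matrices. As before they are evaluated at $\phi+\Lambda^Tx$. The Maxwell operator
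\[
\cM_\phi\coloneqq\begin{pmatrix}0&\i\ep^{-1}\curl\\-\i\mu^{-1}\curl&0\end{pmatrix},
\]
on its maximal domain, is selfadjoint in the space of $(\mathbf E,\mathbf H)\in[L^2(\R^3)]^6$ with $\dive\ep\mathbf E=\dive\mu\mathbf H=0$, equipped with the inner product weighted by $\ep$ and $\mu$.

\begin{theorem}\label{t:max}
For almost every $\Lambda\in\R^{3\times m}$ there is $\omega_0>0$ such that, for every $\phi\in\T^m$, the spectrum of $\cM_\phi$ in $(-\omega_0,\omega_0)$ is non-empty and purely absolutely continuous. On the corresponding spectral subspace, \eqref{e:ball} holds with $\cM_\phi$ in place of $\sqrt{\cH_\phi}$.
\end{theorem}

We use the usual elliptic extension of the second-order Maxwell operator (compare \cite[Chapter 7]{BiSu}),
\begin{equation}\label{e:maxH}
\cH_\phi=\mu^{-1/2}\curl\ep^{-1}\curl\mu^{-1/2}-\mu^{1/2}\grad\dive\mu^{1/2}.
\end{equation}

\begin{proposition}\label{p:max}
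The operators \eqref{e:maxH} satisfy Hypothesis \ref{hyp} on every cube $W$.
\end{proposition}
\begin{proof}
Part \ref{h1} holds as in Section \ref{s:sys}, and the operators are symmetric and non-negative. If $\xi\ne0$, $\xi\times\mu^{-1/2}z=0$ and $\xi\cdot\mu^{1/2}z=0$, then $z=\alpha\mu^{1/2}\xi$ with $\alpha\,\xi\cdot\mu\xi=0$, so $z=0$. This gives \ref{h2}.

Choose $\gamma$ so that \eqref{e:coer} holds for $\ep^{-1}$, $\mu$ and $\mu^{\pm1/2}$. We check \eqref{e:split} with $s=\mu$. In a fibre, $\curl$ is multiplication by $\i\xi_n\times$, which is symmetric for $\langle\cdot,\cdot\rangle_*$. For tempered $u$, put $v\coloneqq\mu^{-1/2}u$ and $g\coloneqq\mu^{1/2}H(\theta)u$. Then
\[
\curl\ep^{-1}\curl v+\mu w=g,\qquad w(n)\coloneqq\xi_n\big(\xi_n\cdot(\mu v)(n)\big).
\]
Since $\curl w=0$, testing first with $w$ and then with $v$ gives
\[
\|w\|_*\le C\|g\|_*,\qquad\|\curl v\|_*^2\le C\|g\|_*\|v\|_*.
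\]
As in \cite[Section 5]{CW}, we separate longitudinal and transversal modes. Write $v=v_N+v_\parallel+v_\perp$, where $v_N\coloneqq1_{N_\delta(\theta)}v$, while $v_\parallel(n)$ and $v_\perp(n)$ are the parts of $1_{R_\delta(\theta)}v(n)$ parallel and orthogonal to $\xi_n$. Then
\[
\|v_\perp\|_*\le\delta^{-1}\|\curl v\|_*,\qquad\|(\mu v)_\parallel\|_*\le\delta^{-2}\|w\|_*.
\]
By \eqref{e:coer},
\[
c\|v_\parallel\|_*^2\le\Re\langle\mu v_\parallel,v_\parallel\rangle_*=\Re\langle(\mu v)_\parallel-\mu v_N-\mu v_\perp,v_\parallel\rangle_*.
\]
Combining these inequalities, we arrive at
\[
\|v\|_*\le C\big(\|v_N\|_*+\delta^{-2}\|g\|_*+\delta^{-1}\|g\|_*^{1/2}\|v\|_*^{1/2}\big).
\]
Young's inequality gives \eqref{e:split}, and Lemma \ref{l:crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:max}]
The orthogonal decomposition
\[
[L^2(\R^3)]^3=\{u;\dive\mu^{1/2}u=0\}\oplus\{u;\curl\mu^{-1/2}u=0\}
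\]
reduces \eqref{e:maxH}. The operator $\cM_\phi^2$ is block diagonal, and the unitary map $\mathbf H\mapsto\mu^{1/2}\mathbf H$ takes its magnetic block to the part of \eqref{e:maxH} in the first summand. The electric block is treated in the same way, with $\ep$ and $\mu$ exchanged. By Proposition \ref{p:max} and Theorem \ref{t:main}, for almost every $\Lambda$ there is $\omega_0>0$ such that each $\cM_\phi^2$ has purely absolutely continuous spectrum in $[0,\omega_0^2)$ and satisfies \eqref{e:ball} there.

Squaring maps null sets to null sets, so $\cM_\phi$ has purely absolutely continuous spectrum in $(-\omega_0,\omega_0)$. On its positive and negative spectral subspaces, $e^{-\i t\cM_\phi}=e^{\mp\i t|\cM_\phi|}$. This gives the assertion on transport.

It remains to see that $0$ is in the spectrum. Take a divergence-free $0\ne\chi\in[C_c^\infty(\R^3)]^3$ and put $\chi_r\coloneqq\chi(\cdot/r)$. Subtract a curl-free field from $\chi_r$ to obtain $\mathbf H_r$ with $\dive\mu\mathbf H_r=0$. As $\chi_r$ is orthogonal in $L^2$ to curl-free fields, $\|\mathbf H_r\|_{L^2}\ge\|\chi_r\|_{L^2}$. On the other hand, $\|\curl\mathbf H_r\|_{L^2}\le Cr^{-1}\|\chi_r\|_{L^2}$. Letting $r\to\infty$ finishes the proof.
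\end{proof}

\end{document}
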